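\documentclass[onecolumn,english,aps,prl]{revtex4}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Exact low-temperature phonon line of lattices with asymmetric interaction potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the phonon line of a one-dimensional momentum-conserving lattice with a smooth asymmetric potential at low temperature $T$. The derivation starts from the Hamiltonian dynamics, and its error bounds hold in the thermodynamic limit. We attach to each site a phase built from long sound waves, and prove that this phase accounts for the nonlinear motion of a phonon up to times of order $1/T$. At any nonzero wave number $q$ the line is then asymptotically Lorentzian, with centre $2\sqrt{k_*}\,|\sin(q/2)|$ and half-width $TV'''^2/(2k_*^{5/2})$, where $T/k_*$ is the variance of a bond length. We also obtain the finite-size form of the line, and prove that the heat current does not decay while the phonon loses its phase. For the Fermi-Pasta-Ulam-$\alpha$-$\beta$ lattice the result corrects the piecewise harmonic treatment at first order in $T$.
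\end{abstract}

\maketitle

An effective phonon treatment (EPT) replaces an anharmonic lattice by a harmonic one with a temperature-dependent force constant \cite{Alabiso,Lepri,Gershgorin,Li}. It is widely used to estimate sound speeds and to discuss heat conduction in low dimensions. For asymmetric potentials, Zhang et al.\ \cite{Zhang} found that the usual constant misses the measured sound speed and that the phonon peaks are much broader. Several constants are now in use. Liu et al.\ \cite{Liu} obtained two from variational bounds, and fluctuating hydrodynamics gives the adiabatic one \cite{Spohn}. Fu and Zhao \cite{FuZhao} proposed the mean $\tilde k=(\tilde k_L+\tilde k_R)/2$ of two one-sided constants, and suggested that the broadening may explain normal heat conduction. None of these approaches proves where a peak lies or what shape it has. Lowest-order diagrammatic theory gives a width independent of the wave number \cite{Pathak}, but does not control the higher orders.

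Rigorous results in the thermodynamic limit have concerned quantities that do not change. Energies of packets of modes and Toda integrals are adiabatic invariants up to times of order $1/T$ for generic potentials \cite{Maiocchi,Grava}; see the recent survey \cite{Survey}. Kinetic damping of equilibrium correlations has been proved for a lattice Schr\"odinger equation in dimension at least four \cite{LS}. Recent kinetic results for chains treat the symmetric potential, with a nonlinearity that vanishes as a power of the size \cite{VW}. In the present paper we solve the motion of a phonon over its whole decay time, at low temperature. This gives the centre, the width and the shape of its line together. We know of no earlier proof of phonon damping in a nonintegrable Hamiltonian chain.

We consider a ring of $N$ particles with
\begin{equation}
H=\sum_{j=1}^N\Big[\frac{p_j^2}{2}+V(r_j)\Big],\qquad
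\dot r_j=p_{j+1}-p_j,\qquad \dot p_j=V'(r_j)-V'(r_{j-1}),
\end{equation}
where $r_j$ is the stretch of bond $j$. Averages $\av{\cdot}$ and $L^p$ norms $\|\cdot\|_p$ refer to the invariant product measure proportional to $\exp[-(H+P\sum_jr_j)/T]$, at a pressure $P=P_0+O(T)$. The potential is smooth on an open interval. We assume that $V_0=V+P_0r$ has a unique global minimum $r_0$, with $V''(r_0)>0$. We also assume that $V_0$ diverges at both ends of the interval, at least linearly at an infinite end, and that $|V'|+|V''|$ is bounded by a polynomial in $V_0$. This covers the Fermi-Pasta-Ulam (FPU) potential
\begin{equation}\label{fpu}
V(r)=\frac12r^2+\frac{\alpha}{3}r^3+\frac{\beta}{4}r^4,\qquad 2\alpha^2<9\beta,\quad P_0=0,
\end{equation}
and the Lennard-Jones and Toda potentials with $P_0>0$. Put $\bar r=\av r$, $\sigma^2=\av{(r-\bar r)^2}$ and
\begin{equation}\label{const}
k_*=\frac{T}{\sigma^2},\qquad \omega_q=2\sqrt{k_*}\,\sin\frac q2,\qquad
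\gamma=\frac{\sigma^3V'''(\bar r)}{2T},\qquad
\Gamma=2\gamma^2\sqrt{k_*}=\frac{TV'''(\bar r)^2}{2k_*^{5/2}} .
\end{equation}
Here $k_*$ is the isothermal stiffness, called $K_L$ in Ref.~\cite{Liu}. The power spectrum $S_q$ of the mode $\hat p_q=(NT)^{-1/2}\sum_je^{-iqj}p_j$ is the probability measure defined by
$C_q(t)=\av{\hat p_q(t)\hat p_q(0)^*}=\int e^{i\Omega t}S_q(d\Omega)$.

Fix $q_0>0$ and an arbitrarily large $K$. Throughout, $T$ is small, $N\ge1/(KT)$, and $q\in(2\pi/N)\mathbb Z$ lies in $[q_0,\pi]$. Constants $C$ and $O(\cdot)$ terms may depend on $q_0$, $K$, $V$ and the pressure law, but not on $N$, $T$, $q$ or $t$. We prove three statements.

(I) \emph{For $|t|\le K/T$,}
\begin{gather}
C_q(t)=e^{-\Psi(t)}\cos\omega_qt+O(T^{1/20}),\label{main}\\
\Psi(t)=\gamma^2N\Big[\cot^2\frac q4\;B\Big(\frac{2\sqrt{k_*}|t|}{N}\sin^2\frac q4\Big)
+\tan^2\frac q4\;B\Big(\frac{2\sqrt{k_*}|t|}{N}\cos^2\frac q4\Big)\Big],\label{Psi}
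\end{gather}
\emph{where $B(x)$ is the piecewise linear function equal to $x^2$ at the integers. In particular $\Psi(t)=\Gamma|t|$ whenever $N\ge2\sqrt{k_*}|t|$.}

(II) \emph{Suppose $\Gamma_0=V'''(r_0)^2/[2V''(r_0)^{5/2}]>0$. If $T\to0$ and $NT\to\infty$, in particular if $N\to\infty$ first, then for all $x_1<x_2$}
\begin{equation}\label{lor}
S_q\big([\omega_q+x_1T,\;\omega_q+x_2T]\big)\longrightarrow\frac12\int_{x_1}^{x_2}\frac{\Gamma_0\,dx}{\pi(x^2+\Gamma_0^2)} .
\end{equation}
The mirror line at $-\omega_q$ carries the other half of the weight.

(III) \emph{Let $J=\sigma(2NT^3)^{-1/2}\sum_j(p_j+p_{j+1})[V'(r_j)+P]$, which is the normalized Green-Kubo heat current up to sign. Then $\|J\|_2=1+O(T)$, and for all $t$}
\begin{equation}\label{cur}
\|J(t)-J(0)\|_2\le C\big(T^{1/2}+T^{19/18}|t|\big).
\end{equation}

We first put the equations in a convenient form. Set $\eps=\sqrt T$, $M=2N$, $\tau=\sqrt{k_*}\,t$, and
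\[
u_{2j}=p_j/\sqrt T,\qquad u_{2j+1}=(r_j-\bar r)/\sigma .
\]
These $M$ variables are independent and centred, with unit variance. We extend them periodically to $\mathbb Z$. Let $\chi_n$ be $1$ for odd $n$ and $0$ for even $n$. The derivative $L$ along the flow in the time $\tau$ is given by
\begin{equation}\label{eom}
Lu_n=F_{n+1}-F_{n-1},\qquad F_n=u_n+\chi_nf(u_n),\qquad u+f(u)=\frac{\sigma}{T}\big[V'(\bar r+\sigma u)+P\big].
\end{equation}
We write $L_0$ for the same operator with $f=0$. For a random variable, $O(\cdot)$ denotes a bound in every $L^p$ with $p<\infty$. The Hermite polynomials are $h_2=u^2-1$, $h_3=u^3-3u$, and so on.

By Laplace's method, $\bar r\to r_0$, $k_*\to V''(r_0)$ and $u_n=O(1)$. Stretches outside any fixed neighbourhood of $r_0$ contribute exponentially little to all moments of $r$, $V'$ and $V''$. Taylor's formula therefore gives, on an odd site,
\[
f=a_0+a_1u+\gamma h_2+\mu h_3+O(\eps^3),\qquad \mu=\frac{\sigma^4V''''(\bar r)}{6T},\qquad 1+a_1-3\mu=\frac{V''(\bar r)}{k_*},
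\]
with $\gamma=O(\eps)$ and $\mu=O(\eps^2)$. Integration by parts gives $\av{(u+f)\phi(u)}=\av{\phi'(u)}$ for polynomials $\phi$. The choices $\phi=1,u$ give $\av f=\av{uf}=0$, that is,
\[
a_0=-\mu\av{u^3}+O(\eps^3),\qquad a_1=-\gamma\av{u^3}-\mu(\av{u^4}-3)+O(\eps^3).
\]
Hence $f=O(\eps)$. The choices $\phi=u^2,u^3$ give $\av{u^3}=-\av{fu^2}=O(\eps)$ and $\av{u^4}-3=-\av{fu^3}=O(\eps)$. Inserting these back, we find $\av{u^3}=-2\gamma+O(\eps^2)$ and
\begin{equation}\label{fexp}
f=\gamma h_2+2\gamma^2u+\mu h_3+O(\eps^3),\qquad f'=2\gamma u+2\gamma^2+3\mu h_2+O(\eps^3).
\end{equation}
Thus, to leading order, $\Gamma/\sqrt{k_*}$ is half the squared skewness of the bond length.

Now put $z=e^{-iq/2}$, $s=\sin(q/2)$, $c=\cos(q/2)$ and $\omega=2s$. The phonon amplitude
\[
A=M^{-1/2}\sum_{n=1}^Mz^nu_n
\]
obeys $L_0A=i\omega A$. For $\gamma\ne0$ the nonlinear term is of order $\eps$, and we must follow it for a time $\eps^{-2}$. The guiding picture is that a long sound wave shifts the frequency of a phonon passing through it. The phonon should therefore collect a phase from all the long waves that it meets, coming from either direction. We remove the coupling by a gauge transformation of the kind used for mobile impurities \cite{ISG} and for the Benjamin-Ono equation \cite{Tao}.

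Let $g$ be a smooth function with $g(x)=\operatorname{sgn}x$ for $|x|\ge1$, let $\operatorname{sgn}0=0$, and set $\ell=\eps^{-3/2}$. Define
\begin{gather}
\theta_n(\tau)=\gamma\sum_\pm b_\pm\sum_{m\in\mathbb Z}(\pm1)^m
\Big\{\operatorname{sgn}(n-m)-g\Big(\frac{n-m+w_\pm\tau}{\ell}\Big)\Big\}u_m,\label{theta}\\
b_+=-\tfrac12\cot\tfrac q4,\qquad b_-=-\tfrac12\tan\tfrac q4,\qquad w_\pm=\pm2-2c .\notag
\end{gather}
Each inner sum runs over a segment of length $|w_\pm\tau|$ with one smoothed end. We abbreviate
\[
[Y_n]=M^{-1/2}\sum_{n=1}^Mz^ne^{i\theta_n}Y_n ,
\]
and use square brackets only in this sense until (I) is proved. Our central claim is a formula for the solution in terms of its initial data:
\begin{equation}\label{sol}
\Big\|A(\tau)-e^{i\omega\tau}M^{-1/2}\sum_nz^ne^{i\theta_n(\tau)}u_n\Big\|_2\le CT^{1/20},\qquad |t|\le K/T .
\end{equation}
Here $A(\tau)$ is evolved by the full nonlinear flow, while $u_n$ and $\theta_n(\tau)$ are evaluated on the initial configuration.

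We begin the proof with the properties of the phase. We repeatedly use Burkholder's inequality: $\|\sum_jd_j\|_p^2\le C_p\sum_j\|d_j\|_p^2$ for martingale differences $d_j$ and $p\ge2$. On the ring, write $\theta_n=\sum_{m=1}^M\vartheta_{nm}u_m$. Since $|\tau|\le CM$, the segments wind a bounded number of times. So $\vartheta_{nm}=\vartheta^+_{nm}+(-1)^m\vartheta^-_{nm}$, where $\vartheta^\pm_{nm}$ depends on $n-m$ and has both size and total variation $O(\eps)$. It follows that
\begin{equation}\label{hold}
\theta_n-\theta_m=O(\eps|n-m|^{1/2}).
\end{equation}
For a sequence $v$ define
\[
\xi_n^\pm(v)=\frac1\ell\sum_{m\in\mathbb Z}(\pm1)^mg'\Big(\frac{n-m+w_\pm\tau}{\ell}\Big)v_m .
\]
By an \emph{average} we mean a bounded linear combination of these, with $v_m=u_m$ or $v_m=\chi_mf(u_m)/\eps$. Since $\ell\ll M$, every average $\xi'$ satisfies
\begin{equation}\label{avg}
\xi'_n=O(\ell^{-1/2}),\qquad \xi'_n-\xi'_m=O(\ell^{-1}|n-m|^{1/2}).
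\end{equation}
Put $\xi_n=\sum_\pm b_\pm\xi_n^\pm(u)$ and $\lambda_n=b_++(-1)^nb_-$. Thus $\lambda_n=-1/s$ for even $n$ and $\lambda_n=-c/s$ for odd $n$. Put also $d_n^\pm=\lambda_nu_n+\lambda_{n+1}u_{n\pm1}$. Differencing Eq.~(\ref{theta}), and summing by parts in $L\theta_n$, we obtain
\begin{align}
\delta_n^\pm\equiv\theta_{n\pm1}-\theta_n&=\pm\gamma(d_n^\pm-\xi_n)+O(\eps^{13/4}),\label{delta}\\
(L-\partial_\tau)\theta_n&=\gamma\{\lambda_n(F_{n-1}+F_{n+1})+2\lambda_{n+1}F_n\}-2c\gamma\xi_n+\eps^2\xi_n'+O(\eps^{13/4}),\label{Ltheta}
\end{align}
where $\xi'$ is an average. In Eq.~(\ref{Ltheta}) the smoothed ends contribute $\gamma\sum_\pm b_\pm\{\mp2\xi_n^\pm(F)+w_\pm\xi_n^\pm(u)\}$, which gives the second and third terms. The remainders come from second-order Taylor expansion of $g$. They are sums of $O(\ell)$ independent centred variables with coefficients $O(\eps\ell^{-2})$, and $\eps\ell^{-3/2}=\eps^{13/4}$.

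Next we need to bound sums that contain the phase. We say that a family $Y_n$ has \emph{range} $D$ if $Y_n$ depends only on sites within distance $D$ of $n$, and $Y_{n+2}$ is the translate of $Y_n$. It is \emph{local} if its range is bounded and $Y_n=O(1)$. Let $Y$ and $E$ have range $D\ge2$. Suppose that
\[
\Big\|\sum_{n\in I}z^nY_n\Big\|_4\le y|I|^{1/2},\qquad \|E_n\|_4\le e_0,\qquad \|E_n-E_m\|_4\le e_1|n-m|^{1/2}
\]
for all intervals $I$ of the ring and all $n,m$. Then
\begin{equation}\label{young}
\Big\|M^{-1/2}\sum_nz^nY_nE_n\Big\|_2\le Cy\big(e_0+e_1\sqrt D\ln D\big).
\end{equation}
The proof is a discrete form of Young's argument \cite{Young}. For an interval with left end $a$, let $\Xi(I)=\sum_{n\in I}z^nY_n(E_n-E_a)$. Halve $I$ into $I'$ and $I''$, with left ends $a$ and $a''$. Then
\[
\Xi(I)=\Xi(I')+\Xi(I'')+(E_{a''}-E_a)\sum_{n\in I''}z^nY_n ,
\]
and the last term has $L^2$ norm at most $ye_1|I|$. Iteration gives $\|\Xi(I)\|_2\le ye_1|I|\lceil\log_2|I|\rceil$. Now cut the ring into blocks with lengths between $D$ and $2D$, or take a single block if $M<2D$. Each block sum is independent of all but a bounded number of the others. The total sum has mean zero, because $z^n$ sums to zero over each parity of $n$. Adding the block covariances proves Eq.~(\ref{young}).

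The phase has range $D=C\eps^{-2}$. With $\Lambda=\ln(1/\eps)$ and an integer $R=\lfloor\eps^{-4/9}\rfloor$, we obtain
\begin{align}
\|[Y_n]\|_2&\le C\eps^{-1}\max_n\|Y_n\|_2 &&\text{for $Y$ of range $C\eps^{-2}$},\label{ba}\\
\|[Y_n]\|_2&\le C\Lambda\sqrt\varrho\,\max_n\|Y_n\|_4 &&\text{for $Y$ of range $\varrho$, with $1\le\varrho\le CR$},\label{bb}\\
\|[Y_n\xi_n']\|_2&\le C\Lambda\,\eps^{1/2} &&\text{for local $Y$ and an average $\xi'$}.\label{bc}
\end{align}
For Eq.~(\ref{ba}), use the same blocks and the triangle inequality within each block. For Eq.~(\ref{bb}), take $E_n=e^{i\theta_n}$, so that $e_0=1$ and $e_1\le C\eps$. Here $y\le C\sqrt\varrho\max_n\|Y_n\|_4$. Indeed, the centred part of $Y$ splits into $O(\varrho)$ classes of independent terms, and its mean gives bounded geometric sums since $z^2\neq1$. For Eq.~(\ref{bc}), take $E_n=\xi_n'e^{i\theta_n}$. Then $e_0\le C\eps^{3/4}$ and $e_1\le C\eps^{3/2}$ by Eqs.~(\ref{hold}) and (\ref{avg}).

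We write $\simeq$ for equality up to an error of $L^2$ norm $O(\eps^{9/4})$. By Eqs.~(\ref{ba})--(\ref{bc}), three kinds of terms may then be dropped inside a bracket:
\begin{itemize}
\item terms that are $O(\eps^{13/4})$, such as $\eps^2\xi_n^2$, $\eps^3\xi_n$ and fourth-order Taylor remainders;
\item $\eps^3$ times a local family;
\item $\eps^2$ times the product of a local family and an average.
\end{itemize}

We can now compute the action of $\mathcal L=L-\partial_\tau-i\omega$. Shifting the summation index gives the exact rules
\begin{equation}\label{shift}
[z^{-1}Y_{n-1}]=[Y_ne^{i\delta_n^+}],\qquad [zY_{n+1}]=[Y_ne^{i\delta_n^-}],
\end{equation}
and hence
\begin{equation}
\mathcal L[u_n]=\big[F_n(z^{-1}e^{i\delta_n^-}-ze^{i\delta_n^+})-i\omega u_n+iu_n(L-\partial_\tau)\theta_n\big].
\end{equation}
Insert Eqs.~(\ref{fexp}), (\ref{delta}) and (\ref{Ltheta}), and expand the exponentials to third order. The terms of order one cancel, because $z^{-1}-z=i\omega$. The two terms $\pm2ic\gamma\xi_nu_n$ cancel as well. What remains at first order is $i\gamma$ times
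\begin{equation}\label{first}
(2s\chi_n-2c\lambda_n+2\lambda_{n+1})u_n^2+W_n-z^{-1}W_{n-1}-\omega\chi_n,\qquad
W_n=(\lambda_n-z\lambda_{n+1})u_nu_{n+1}.
\end{equation}
The coefficient of $u_n^2$ is zero for both parities of $n$; this is the reason for the choice of $b_\pm$. By Eq.~(\ref{shift}), the other terms are in fact of second order:
\begin{align*}
i\gamma[W_n-z^{-1}W_{n-1}]&=i\gamma[W_n(1-e^{i\delta_n^+})]\simeq\gamma^2[W_nd_n^+],\\
-i\gamma\omega[\chi_n]&=-\gamma[\chi_{n+1}(e^{i\delta_n^+}-e^{i\delta_n^-})]\simeq-i\gamma^2[\chi_{n+1}(d_n^++d_n^-)].
\end{align*}
Collecting all second-order terms, we have
\begin{equation}\label{second}
\mathcal L[u_n]\simeq i\omega\mu[\chi_nh_3(u_n)]+\gamma^2[G^1_n+\dots+G^6_n],
\end{equation}
with the $G^j_n$ listed below. The right column is explained after the list.
\[
\begin{array}{l@{\qquad}l}
G_n^1=2i\omega\chi_nu_n & 4is\\[2pt]
G_n^2=-i\chi_nh_2(u_n)(z^{-1}d_n^-+zd_n^+) & 4ic^2/s\\[2pt]
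G_n^3=-\tfrac12u_n\{z^{-1}(d_n^-)^2-z(d_n^+)^2\} & -4i(1+c^2)/s\\[2pt]
G_n^4=iu_n\{\lambda_n\chi_{n+1}(h_2(u_{n-1})+h_2(u_{n+1}))+2\lambda_{n+1}\chi_nh_2(u_n)\} & -4i/s\\[2pt]
G_n^5=W_nd_n^+ & 2i(1+c^2)/s\\[2pt]
G_n^6=-i\chi_{n+1}(d_n^++d_n^-) & 2i(1+c^2)/s
\end{array}
\]
Call a product $\prod_ah_{m_a}(u_a)$ over distinct sites a Wick monomial of degree $\sum_am_a$. Using $u^3=h_3+3u$ and $u^2=h_2+1$, split each $G^j_n$ into a cubic Wick polynomial and a linear part. By Eq.~(\ref{shift}), all linear parts together may be replaced by $\eta_nu_n$, with $\eta_n$ of period two. The sum $\eta_0+\eta_1$ is found by substituting $u_n\to1$ and $u_{n\pm1}\to z^{\mp1}$ in the linear parts and adding the two parities. The right column gives the contribution of each $G^j_n$. For example, the linear part of $u_n(d_n^\pm)^2$ is $(3\lambda_n^2+\lambda_{n+1}^2)u_n+2\lambda_n\lambda_{n+1}u_{n\pm1}$, and $\lambda_0^2+\lambda_1^2=(1+c^2)/s^2$, which gives the third entry.

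The six entries add up to $4i(s^2+c^2-1)/s=0$. This cancellation selects the constant $k_*$, since a nonzero sum would shift the frequency at order $T$. We conclude that
\begin{equation}\label{red}
\mathcal L[u_n]\simeq\gamma^2\eta_0[(-1)^nu_n]+\eps^2[G_n],
\end{equation}
where $G_n$ is a local cubic Wick polynomial. The first term is not resonant. Indeed, Eq.~(\ref{shift}) gives
\begin{equation}\label{nonres}
\gamma^2\mathcal L[(-1)^nu_n]\simeq-2i\omega\gamma^2[(-1)^nu_n].
\end{equation}

The cubic term does have resonances, but they occupy a small set of wave numbers. We show the following. Let $G_n$ be a local Wick polynomial of degree $d=3$ or $4$, let $|\nu|\le2$ be real, and let $|\zeta|=1$. Then $G_n=(L_0-i\nu)X_n+Z_n$, where $X$ and $Z$ have range $CR$ and
\begin{equation}\label{corr}
\begin{gathered}
X_n=O(R),\qquad (L-L_0)X_n=O(\eps R^{3/2}),\qquad |\av{Z_n}|\le C\eps R^{1/2},\\
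\Big\|\sum_{n\in I}\zeta^n(Z_n-\av{Z_n})\Big\|_4\le CR^{-1/4}|I|^{1/2}.
\end{gathered}
\end{equation}
To see this, write $Y=\sum\mathcal K(j_1,\dots,j_d):\!u_{j_1}\cdots u_{j_d}\!:$ for a Wick polynomial with symmetric kernel $\mathcal K$. If $\mathcal K$ is supported on tuples of diameter at most $CR$, then
\begin{equation}\label{wick}
\|Y-\av Y\|_p\le C_p\|\mathcal K\|_{\ell^2}.
\end{equation}
For products of centred one-site factors this follows by applying Burkholder's inequality once for each factor. The only factors that are not centred are $h_3$ and $h_4$, whose means are $O(\eps)$. Centring them leaves a constant and, for $d=4$, a linear term. By the Cauchy-Schwarz inequality, the coefficients of this linear term have $\ell^2$ norm at most $C\eps R^{1/2}\|\mathcal K\|_{\ell^2}$, and $\eps R^{1/2}\le1$. This proves Eq.~(\ref{wick}). If the whole support has diameter $CR$, the same argument gives $|\av Y|\le C\eps R^{1/2}\|\mathcal K\|_{\ell^2}$.

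The operator $L_0$ generates rotations of $u$, so it commutes with Wick ordering. Thus $L_0-i\nu$ multiplies the Fourier transform $\hat{\mathcal K}(\varphi)=\sum_j\mathcal K(j)e^{i\varphi\cdot j}$ by $i\Delta$, where
\[
\Delta=\sum_{a=1}^d2\sin\varphi_a-\nu,\qquad |\Delta|\le10 .
\]
Define a polynomial $\Pi$ of degree $2R$ by $\Pi(\sin x)=(2R+1)^{-1}\sum_{|j|\le R}\cos2jx$. On $|x|\le1$ it satisfies $|\Pi(x)|\le\min\{1,1/(R|x|)\}$ and $|1-\Pi(x)|\le\pi R|x|$. For each parity of $n$, with sites counted from $n$, define the kernels of $Z_n$ and $X_n$ by
\[
\hat Z=\Pi(\Delta/10)\,\hat G,\qquad \hat X=\frac{1-\Pi(\Delta/10)}{i\Delta}\,\hat G .
\]
Both are trigonometric polynomials of degree $CR$. The kernels of $Z$ and $X$ have $\ell^2$ norms at most $C$ and $CR$, which gives the first and third bounds in Eq.~(\ref{corr}). The second follows from $(L-L_0)X_n=\sum_j\chi_{j+1}\{f(u_{j+1})-f(u_{j-1})\}\partial X_n/\partial u_j$. There we apply Eq.~(\ref{wick}) to each derivative, and the Cauchy-Schwarz inequality to the $O(R)$ values of $j$.

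For the last bound, consider a slice on which $\sum_a\varphi_a$ is constant. Fixing $\varphi_3,\dots,\varphi_d$ fixes $\kappa=\varphi_1+\varphi_2$, and then $\Delta=4\sin(\kappa/2)\cos(\varphi_1-\kappa/2)+\mathrm{const}$. The set of $\varphi_1$ with $|\Delta|\le\delta$ therefore has measure at most $C(\delta/|\sin(\kappa/2)|)^{1/2}$. Integration over $\varphi_3$ shows that $\{|\Delta|\le\delta\}$ has measure at most $C\delta^{1/2}$ on every slice. Summing over dyadic $\delta\ge1/R$, we find $\int|\hat Z|^2\le CR^{-1/2}$ on every slice. It suffices to treat $|I|\le N$, so that nothing wraps around the ring, and one parity of $n$ at a time. The kernel of $\sum_n\zeta^nZ_n$ then has Fourier transform $\hat Z\sum_n\zeta^ne^{in\sum_a\varphi_a}$. By Parseval's identity in the variable $\sum_a\varphi_a$, its squared $\ell^2$ norm is at most $CR^{-1/2}|I|$. Equation (\ref{wick}) now completes the proof of Eq.~(\ref{corr}).

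Apply this to $G_n$ in Eq.~(\ref{red}), with $\nu=\omega$ and $\zeta=z$, and define the dressed amplitude
\[
U_\tau=[u_n]+\frac{\gamma^2\eta_0}{2i\omega}[(-1)^nu_n]-\eps^2[X_n].
\]
Equations (\ref{red}) and (\ref{nonres}) give
\[
\mathcal LU_\tau\simeq\eps^2\big[Z_n-(L-L_0)X_n-iX_n(L-\partial_\tau)\theta_n\big].
\]
The first term in the bracket contributes at most $C\Lambda R^{-1/4}$, by Eqs.~(\ref{young}) and (\ref{corr}). The second contributes at most $C\Lambda\eps R^2$, by Eq.~(\ref{bb}). In the third, $(L-\partial_\tau)\theta_n$ is $\eps$ times a local family plus $O(\eps^{7/4})$. By Eqs.~(\ref{bb}) and (\ref{ba}) it contributes at most $C(\Lambda\eps R^{3/2}+\eps^{3/4}R)$. With our choice of $R$,
\begin{equation}\label{res}
\|\mathcal LU_\tau\|_2\le C\Lambda\,\eps^{2+1/9},\qquad \|U_\tau-[u_n]\|_2\le C\Lambda\,\eps^{4/3}.
\end{equation}

These are static estimates. As in Refs.~\cite{Maiocchi,Grava}, invariance of the measure turns them into dynamical ones. For a trajectory $u(\cdot)$, differentiate $e^{i\omega\tau'}U_{\tau'}(u(\tau-\tau'))$ in $\tau'$ and integrate. This gives
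\[
U_0(u(\tau))-e^{i\omega\tau}U_\tau(u(0))=\int_0^\tau e^{i\omega\tau'}(\mathcal LU_{\tau'})(u(\tau-\tau'))\,d\tau' .
\]
By invariance, the right side has $L^2$ norm at most $C\Lambda\eps^{1/9}$ for $|\tau|\le C\eps^{-2}$. At $\tau=0$ the phase has range $\ell$. We may thus use Eq.~(\ref{young}) with $Y_n=u_n$, $E_n=e^{i\theta_n}-1$, $e_0\le C\eps\sqrt\ell$ and $e_1\le C\eps$. Together with Eq.~(\ref{res}) it yields $\|U_0-A\|_2\le C\Lambda\eps^{1/4}$. Since $\Lambda\eps^{1/9}\le CT^{1/20}$, the solution formula (\ref{sol}) is proved.

The line shape now follows from a static average. We have $\hat p_q=(2/M)^{1/2}\sum_{m\ \rm even}z^mu_m$. Also, $\sqrt2\,\hat p_q$ is the difference between $A$ and its image under $p\to-p$. Time reversal therefore gives
\[
\sqrt2\,C_q(t)=\av{A(\tau)\hat p_q^*}+\av{A(-\tau)\hat p_q^*}.
\]
For even $m$ the variable $u_m$ is Gaussian, so
\[
\av{u_nu_me^{i\theta_n}}=\delta_{nm}\av{e^{i\theta_n}}+i\vartheta_{nm}\av{u_ne^{i\theta_n}} .
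\]
Summation by parts gives $\sum_{m\ \rm even}z^{-m}\vartheta_{nm}=O(\eps)$. Hence $\sqrt2\av{[u_n]\hat p_q^*}=\av{e^{i\theta_0}}+O(\eps)$. The phase $\theta_0$ is a sum of $O(\eps^{-2})$ independent centred terms of size $O(\eps)$, so
\[
\av{e^{i\theta_0}}=\exp\Big\{-\frac12\sum_m\vartheta_{0m}^2+O(\eps)\Big\}.
\]
In this sum the cross term $\sum_m(-1)^m\vartheta_{0m}^+\vartheta_{0m}^-$ is $O(\eps^2)$, again by summation by parts. Except at $O(\ell)$ sites, $|\vartheta^\pm_{0m}|$ equals $2|\gamma b_\pm|$ times the number of times that a segment of length $|w_\pm\tau|$ covers the site $m$. For a segment of length $xM$, the squares of these numbers add up to $MB(x)+O(1)$. Thus
\[
\frac12\sum_m\vartheta_{0m}^2=2\gamma^2M\sum_\pm b_\pm^2\,B\Big(\frac{|w_\pm\tau|}{M}\Big)+O(\eps^2\ell)=\Psi(t)+O(\eps^{1/2}),
\]
where we used $|w_+|=4\sin^2(q/4)$ and $|w_-|=4\cos^2(q/4)$. Together with Eq.~(\ref{sol}) this proves (I). Its last assertion holds because $B(x)=x$ for $0\le x\le1$.

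For (II), let $\phi(x)=\int\hat\phi(y)e^{ixy}dy$, with $\hat\phi$ smooth and compactly supported. Since $\Gamma/T\to\Gamma_0$, statement (I) and the Riemann-Lebesgue lemma give
\[
\int\phi\Big(\frac{\Omega-\omega_q}{T}\Big)S_q(d\Omega)=\int\hat\phi(y)e^{-i\omega_qy/T}C_q(y/T)\,dy\longrightarrow\frac12\int\hat\phi(y)e^{-\Gamma_0|y|}dy .
\]
Such $\phi$ are uniformly dense among continuous functions vanishing at infinity, and the limit measure has no atoms. This proves Eq.~(\ref{lor}). If $\Gamma_0=0$, the same argument shows that the line shrinks to a point on the scale $T$.

Equation (\ref{Psi}) also describes smaller rings. Since $0\le B(x)-x^2\le1/4$, we have $\Psi(t)=\gamma^2\omega_q^2t^2/(2N)+O(NT)$. The decay thus crosses over from Gaussian to exponential as $NT$ grows. The Gaussian part is the frequency spread caused by the fluctuation of the total length at fixed pressure.

Next we turn to the heat current, $J=M^{-1/2}\sum_nF_nF_{n+1}$. Independence gives $\|J\|_2^2=1+\av{f^2}=1+O(T)$. We add to $J$ the cubic term of the third Toda integral, as in Ref.~\cite{Grava}. Equation (\ref{eom}) gives exactly
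\[
L\Big(\sum_nF_nF_{n+1}+\frac{2\gamma}{3}\sum_{n\ \rm even}u_n^3\Big)=\sum_{n\ \rm odd}\{f'(u_n)-2\gamma F_n\}(u_{n+1}^2-u_{n-1}^2).
\]
By Eq.~(\ref{fexp}), $f'-2\gamma F=2\gamma^2+(3\mu-2\gamma^2)h_2+O(\eps^3)$, and the constant telescopes. The right side is therefore a sum of terms $\eps^2G_n$, with $G_n$ a local quartic Wick polynomial, plus $\eps^3$ times a local family. Apply Eq.~(\ref{corr}) with $d=4$, $\nu=0$ and $\zeta=1$, and set
\[
Q=J+M^{-1/2}\Big(\frac{2\gamma}{3}\sum_{n\ \rm even}u_n^3-\eps^2\sum_nX_n\Big).
\]
For a family of range $CR$, the standard deviation of $M^{-1/2}\sum_nY_n$ is at most $C\sqrt R\max_n\|Y_n\|_2$. Hence $Q-J$ has standard deviation at most $C\eps$. Also $LQ$ has mean zero by invariance, so
\[
\|LQ\|_2\le C\eps^2(R^{-1/4}+\eps R^2+\eps)\le CT^{19/18}.
\]
Integration in time proves (III). For this observable the conservation thus lasts beyond the generic time $1/T$ of Refs.~\cite{Maiocchi,Grava}. In particular, on any fixed number of phonon decay times $1/\Gamma$, the current correlation stays at $1-o(1)$.

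Finally we compare the effective constants for the FPU lattice (\ref{fpu}) at its natural length, $\bar r=0$, where $P=-\alpha T+O(T^2)$. The relation $V''(\bar r)/k_*=1+2\gamma^2-3\mu+O(\eps^3)$ gives
\begin{equation}
k_*=1+(3\beta-2\alpha^2)T+O(T^{3/2}),\qquad \Gamma=2\alpha^2T+O(T^2).
\end{equation}
The one-sided constants of Ref.~\cite{FuZhao} are $\av{rV'}_\pm/\av{r^2}_\pm$, with averages over the two half lines. In the variable $x=r/\eps$ the bond density is proportional to $e^{-x^2/2}\{1-\eps\alpha(x^3/3-x)+\dots\}$. Gaussian integration gives
\[
\frac{\av{x^3}_\pm}{\av{x^2}_\pm}=\pm\sqrt{\frac8\pi}+\eps\alpha\Big(\frac{8}{3\pi}-2\Big)+O(\eps^2),\qquad
\frac{\av{x^4}_\pm}{\av{x^2}_\pm}=3+O(\eps).
\]
The adiabatic sound speed obeys the thermodynamic identity $c_s^2=k_*+T(\partial_TP)_{\bar r}^2/c_V$, with $c_V\to1$. To first order in $T$, therefore,
\begin{equation}
\tilde k=k_*+\frac{8}{3\pi}\alpha^2T,\qquad c_s^2=k_*+\alpha^2T,\qquad \av{V''}=k_*+2\alpha^2T .
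\end{equation}
By (II), only $k_*$ gives the centre of the line at this order when $\alpha\neq0$. At $\bar r=0$ it equals the traditional constant $\av{rV'}/\av{r^2}$, provided that the pressure is kept in the average.

The piecewise harmonic formula misses the centre by $(4/3\pi)\Gamma\sin(q/2)$. This is less than half of the half-width, so it is easily overlooked in a spectrum. That formula is close to $c_s^2$ because $8/3\pi\approx0.85$ is close to one. There is no conflict with hydrodynamics, which concerns $q\to0$ at fixed $T$, whereas we let $T\to0$ at fixed $q$. A single constant cannot describe both limits.

To summarize, we have proved that at low temperature a phonon in an asymmetric chain evolves by acquiring a random phase from long sound waves. Its line is Lorentzian, with the centre set by the variance of the bond length and the width by its skewness. The constant $k_*$ and a wave-number-independent width had appeared in approximate theories \cite{Liu,Pathak}. The solution formula (\ref{sol}) shows that they describe the true dynamics, and gives the finite-size law (\ref{Psi}). Since the heat current survives this dephasing, the linewidth is not its relaxation rate and cannot by itself explain normal conduction. Our proof is restricted to low temperature, the constant-pressure ensemble, wave numbers away from zero and potentials that are smooth at the minimum. It does not cover the piecewise harmonic potential itself, and we have not optimized the error exponents.

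\end{document}
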